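# On the exactness of Dynamical Mean-Field Theory for high-dimensional Hubbard models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether Dynamical Mean-Field Theory (DMFT) gives the free energy of the Hubbard model as the coordination number diverges. We prove that it does, at every temperature and interaction strength, for the attractive model at any chemical potential and for the half-filled repulsive model on bipartite graphs. On a class of graphs containing the hypercubic lattices, the log-partition function equals, to leading order, the largest value of the DMFT functional over solutions of the site-dependent DMFT equations. The equations are posed in a symmetry-breaking field, which can then be sent to zero. On the Bethe lattice we obtain the usual one- or two-sublattice formula. The proof identifies DMFT with the Naive Mean-Field approximation for an auxiliary field. It controls this approximation by the "low Hessian complexity" strategy that Mukherjee, Qiu and Sen introduced for generalized linear models.

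## 1. Introduction

DMFT is a standard tool for strongly correlated electrons [GKKR96]. It replaces a lattice of interacting fermions by one interacting site, coupled to a free bath that is fixed self-consistently. Its justification is the claim that this replacement becomes exact when the number of neighbours tends to infinity [MV89, GK92, Ja92]. The claim is derived by power counting, one order at a time, in a formal expansion. This does not control the expansion at strong coupling or low temperature, and we know of no proof for the Hubbard model in these regimes.

This article gives a proof for the free energy, in the two classical settings that have no sign problem. Let $c_{i\uparrow},c_{i\downarrow}$, $i\in[N]$, be fermionic annihilation operators. Put $n_{is}=c_{is}^\dagger c_{is}$ and $\Psi_i=(c_{i\uparrow},c_{i\downarrow}^\dagger)^\top$, and let $\sigma_x,\sigma_z$ be the Pauli matrices. For a real symmetric matrix $T$ with zero diagonal, set

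$$
H=\sum_{i,j}T_{ij}\Psi_i^\dagger\sigma_z\Psi_j+\sum_i h_i,\qquad
h_i=-U\big(n_{i\uparrow}-\tfrac12\big)\big(n_{i\downarrow}-\tfrac12\big)+\Psi_i^\dagger(-\mu\sigma_z+\eta\sigma_x)\Psi_i ,
$$

and $Z=\operatorname{Tr}e^{-\beta H}$. The first sum is the usual hopping term $\sum T_{ij}c_{is}^\dagger c_{js}$. Throughout, $\beta>0$, $U\ge0$, $\mu\in\mathbb R$ and $\eta>0$ are fixed.

**Example 1 (Attractive model).** $H$ is the attractive Hubbard Hamiltonian with chemical potential $\mu$ and pairing field $\eta$.

**Example 2 (Repulsive model).** Suppose that $T$ is supported on a bipartite graph with sublattice signs $s_i=\pm1$, and that $\mu=0$. The unitary map $c_{i\downarrow}\mapsto s_ic_{i\downarrow}^\dagger$ turns $H$ into the repulsive Hubbard Hamiltonian at half filling, in a staggered magnetic field $\eta$.

**Assumption 1 (Properties of $T$).** $T$ is supported on the edges of a connected graph of maximum degree at most $D$, and $|T_{ij}|\le D^{-1/2}$. For a fixed $\kappa$, whenever $\operatorname{dist}(i,j)=r\geq1$, at most $\kappa r$ neighbours of $j$ lie within distance $r$ of $i$.

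The torus $(\mathbb Z/L\mathbb Z)^d$, $L\geq 3$, satisfies this with $D=2d$ and $\kappa=2$. So does every connected $D$-regular graph of girth at least $2D+2$, with $\kappa=1$. The scaling $D^{-1/2}$ is that of [MV89].

We now define DMFT. Let $\mathfrak h=L^2([0,\beta];\mathbb R^2)$, with functions extended antiperiodically.

**Definition 1 (Impurity model).** For a Hilbert–Schmidt operator $\Delta$ on $\mathfrak h$, let

$$
Z_{\rm imp}(\Delta)=\operatorname{tr}\Big[e^{-\beta h}\,\mathcal T\exp\Big(-\iint\Psi^\dagger(\tau)\Delta(\tau,\tau')\Psi(\tau')\,d\tau\,d\tau'\Big)\Big].
$$

Here $h$ and $\Psi$ refer to a single site, $O(\tau)=e^{\tau h}Oe^{-\tau h}$, $\mathcal T$ is time ordering, and the exponential is defined by its power series. The impurity Green function is defined by $d\log Z_{\rm imp}=\operatorname{Tr}(G_{\rm imp}(\Delta)\,d\Delta)$.

An operator on $\mathfrak h$ is *stationary* if it commutes with time shifts. It then acts on $e^{i\omega\tau}\mathbb C^2$, $\omega\in\frac\pi\beta(2\mathbb Z+1)$, as a $2\times2$ matrix $X(\omega)=\overline{X(-\omega)}$. We call such a family of matrices *admissible* if every $\sigma_xX(\omega)$ has positive semidefinite Hermitian part. For the customary form $X=ia+b\sigma_z+c\sigma_x$ with $a,b,c$ real, this says that the anomalous part $c$ has the sign of the field $\eta$.

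**Definition 2 (DMFT).** Let $\Sigma_1,\dots,\Sigma_N$ be admissible, and suppose that the matrices $M_i(\omega)=(i\omega-\mu\sigma_z+\eta\sigma_x+\Sigma_i(\omega))^{-1}$ are square summable in $\omega$. Put

$$
G(\omega)=\Big(\bigoplus_iM_i(\omega)^{-1}+T\otimes\sigma_z\Big)^{-1},\qquad \Delta_i(\omega)=G_{ii}(\omega)^{-1}-M_i(\omega)^{-1}.
$$

We call $\Sigma$ a *DMFT solution* if $G_{ii}=G_{\rm imp}(\Delta_i)$ for all $i$. Its *DMFT functional* is

$$
\Omega(\Sigma)=\sum_i\log Z_{\rm imp}(\Delta_i)+\sum_\omega\log\left|\frac{\prod_i\det G_{ii}(\omega)}{\det G(\omega)}\right|.
$$

These are the standard equations and functional [GKKR96], in the site-dependent form [PN99] that accommodates ordered phases. The proofs show that all these expressions are well defined.

**Theorem 1.** *Under Assumption 1, DMFT solutions exist, and*

$$
\Big|\log Z-\sup_{\Sigma\ \text{DMFT solution}}\Omega(\Sigma)\Big|\le\varepsilon(D)\,N ,
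$$

*where $\varepsilon(D)\to0$ as $D\to\infty$. The function $\varepsilon(\cdot)$ depends only on $\beta,U,\mu,\eta,\kappa$.*

The bound is uniform in $N$, so the thermodynamic limit may be taken before $D\to\infty$. No uniqueness is assumed, and the theorem says how to choose among competing solutions. The field $\eta$ can be removed afterwards.

**Corollary 1.** *Let $Z_0$ and $E_0$ be the partition function and ground state energy at $\eta=0$, in Example 1 or Example 2. Let $\Omega^*_{\beta,\eta}$ be the supremum in Theorem 1. Then*

$$
|\log Z_0-\Omega^*_{\beta,\eta}|\le(\beta\eta+\varepsilon(D))N,\qquad
|E_0+\beta^{-1}\Omega^*_{\beta,\eta}|\le\Big(\eta+\frac{\log4+\varepsilon(D)}{\beta}\Big)N .
$$

Our last result removes the site dependence on the Bethe lattice. For admissible, square summable $\Delta_A,\Delta_B$, consider the equations

$$
\Delta_A=-\sigma_zG_{\rm imp}(\Delta_B)\sigma_z,\qquad \Delta_B=-\sigma_zG_{\rm imp}(\Delta_A)\sigma_z. \tag{1}
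$$

**Theorem 2 (Bethe lattice).** *Consider connected $D$-regular graphs of girth at least $2D+2$, with $D\to\infty$, whose adjacency eigenvalues other than $\pm D$ are $o(D)$. Let $|T_{ij}|=D^{-1/2}$ on the edges. If the graphs are bipartite, then*

$$
\frac{\log Z}{N}\longrightarrow\sup\ \frac12\Big[\log Z_{\rm imp}(\Delta_A)+\log Z_{\rm imp}(\Delta_B)+\sum_\omega\operatorname{tr}\big(\sigma_z\Delta_A(\omega)\sigma_z\Delta_B(\omega)\big)\Big],
$$

*where the supremum is over solutions of (1). If they are not bipartite, the same holds with the restriction $\Delta_A=\Delta_B$.*

Ramanujan graphs provide examples of both kinds [LPS88].

**Notations:** $\|\cdot\|$ and $\|\cdot\|_2$ are the operator and Hilbert–Schmidt norms, and $|v|$ is the norm of a vector. We write $\det_2$ for the regularized Fredholm determinant [Si05, Ch. 9]. Unless stated otherwise, constants $C$ depend only on $\beta,U,\mu,\eta,\kappa$. The symbol $o(\cdot)$ refers to $D\to\infty$, uniformly in the graph and in all other variables.

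### 1.1 Prior Work

(i) **Dynamical mean-field theory:** The limit $D\to\infty$ is due to Metzner and Vollhardt [MV89], and the locality of the self-energy to Müller-Hartmann [MH89]. The impurity formulation was found by Brandt and Mielsch for the Falicov–Kimball model [BM89], and by Georges–Kotliar and Jarrell for the Hubbard model [GK92, Ja92]. Janiš and Vollhardt [JV92] derived DMFT as a generalized coherent potential approximation (CPA). That derivation is the closest formal precedent for ours.

(ii) **Rigorous results:** Cancès, Kirsch and Perrin-Roussel [CKP24] prove existence of solutions for an approximate version of the DMFT equations. Neu and Speicher [NS95] realize the CPA exactly in a non-interacting model with freely independent disorder. Product-state approximations on graphs of high degree are known for spins [BH13] and for quadratic fermionic Hamiltonians [NSZ+26]. Those results normalize each bond to size $1/D$. At the scale $D^{-1/2}$, fermionic product states miss the entire kinetic energy.

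(iii) **Non-linear large deviations:** The Naive Mean-Field (NMF) approximation is accurate when the gradient of the Hamiltonian has low complexity [CD16, El18, Au19]. For quadratic Hamiltonians it suffices that the Hessian have small Frobenius norm [BM17]. Mukherjee, Qiu and Sen [MQS24] treat the non-quadratic Hamiltonians of generalized linear models. They combine a small off-diagonal Hessian at every point with a bound on the number of distinct local approximations. They then identify a parametric family that contains approximate optimizers. We follow this plan for a different Hamiltonian.

### 1.2 Technical Contributions

(i) **DMFT as an NMF approximation:** A continuous-time auxiliary field, of the type used in [RHJ99], turns $Z$ into a classical partition function with a product prior and a log-determinant Hamiltonian. The field $\eta$ bounds the inverse of the relevant operator for every configuration. This is the mechanism of Vafa and Witten [VW84a]. We choose the auxiliary field so that the prior has compact support. The parametric family of optimizers turns out to be the family of impurity models.

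(ii) **Low complexity of the log-determinant:** The hopping matrix has norm of order $\sqrt D$ on the hypercubic lattice, so its Neumann series is of no direct use. A Combes–Thomas estimate [CT73] shows nevertheless that the off-diagonal Hessian has squared Frobenius norm $o(N)$. We also show that the gradient can be predicted from a small random set of coordinates, by a form of Maurey's sampling argument. Conditioning on these coordinates, as in [JKR19], then replaces the net of [MQS24].

(iii) **Exact, stationary solutions:** A Grönwall argument evaluates the NMF functional through the CPA equations. We solve those by the Earle–Hamilton theorem, as in [HRS07]. An NMF optimizer could a priori break translation invariance in imaginary time. We rule out any gain from this by inserting a small density of free probe sites. The inequality used there adapts the parity argument of [VW84b].

**Organization:** Section 2 discusses what remains open. Section 3 contains the proofs, and Section 4 the lemmas that they use.

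## 2. Discussion

(i) **The sign problem:** We do not treat the doped or frustrated repulsive model. Its auxiliary-field weights change sign, so the NMF approximation has no direct meaning.

(ii) **Spatial order:** On the hypercubic lattice, Theorem 1 reduces the free energy to a problem within DMFT. It does not decide which spatial pattern maximizes $\Omega$. Theorem 2 settles this point only for the Bethe lattice.

(iii) **Finer information:** By convexity, Theorem 2 gives the limiting density, double occupancy and order parameter wherever the limit is differentiable. We prove nothing about real-frequency spectral functions, and we obtain no explicit rate $\varepsilon(D)$.

## 3. Proofs

From now on we replace each propagator $g$ (such as $G$, $M_i$, $G_{\rm imp}$) by $g\sigma_x$, and each hybridization $\Delta$ by $\sigma_x\Delta$, keeping the same letters. Products $g\Delta$ are unchanged. The hopping becomes the real skew-symmetric operator

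$$
\mathbb T=T\otimes J,\qquad J=\sigma_x\sigma_z .
$$

A bounded operator $X$ is *accretive* if $\langle v,Xv\rangle\ge0$ for all $v$. Let

$$
\mathcal M=\{m:\ \langle v,mv\rangle\ge\eta|mv|^2\ \text{for all }v\}=\{m:\|2\eta m-1\|\le1\}.
$$

This set is convex and closed under transposition, and its elements have norm at most $1/\eta$. For Hilbert–Schmidt $m\in\mathcal M$ and accretive $X$, write

$$
m[X]=(1+mX)^{-1}m,\qquad \ell(m,X)=\log\det(1+mX),
$$

the latter when $X$ is Hilbert–Schmidt. The inverse exists by Lemma 1. The determinant is positive, since it does not vanish along $sX$, $0\le s\le1$.

Let $\mathbf m=m_1\oplus\dots\oplus m_N$ with Hilbert–Schmidt $m_i\in\mathcal M$. Let $\mathbf m^{(i)}$ be obtained by setting $m_i=0$. Let $E_i:\mathfrak h\to\mathfrak h^N$ be the $i$-th embedding, and $K_i=\mathbb TE_i$, so that $\|K_i\|\le1$. Define

$$
f(\mathbf m)=\log{\det}_2(1+\mathbf m\mathbb T),\qquad G(\mathbf m)=\mathbf m[\mathbb T],\qquad \Gamma(\mathbf m)=\mathbb T-\mathbb TG(\mathbf m)\mathbb T,
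$$

$$
\Delta_i(\mathbf m)=\Gamma(\mathbf m^{(i)})_{ii}=K_i^\top G(\mathbf m^{(i)})K_i .
$$

The *cavity field* $\Delta_i(\mathbf m)$ is accretive, has norm at most $1/\eta$, and does not depend on $m_i$. By Lemma 2,

$$
f(\mathbf m)=f(\mathbf m^{(i)})+\ell(m_i,\Delta_i(\mathbf m)),\qquad G(\mathbf m)_{ii}=m_i[\Delta_i(\mathbf m)]. \tag{2}
$$

Thus the cavity fields encode the discrete gradient of $f$.

### 3.1 A classical Gibbs measure

Let $z=\operatorname{tr}e^{-\beta h}$.

**Proposition 1.** *There is a shift-invariant probability measure $P_0$ on $\mathcal M$, independent of $T$ and carried by injective operators, whose support is compact for $\|\cdot\|_2$, such that*

$$
Z=z^N\int e^{f(\mathbf g)}\,dP_0^{\otimes N}(\mathbf g),\qquad Z_{\rm imp}(X)=z\int\det(1+gX)\,dP_0(g). \tag{3}
$$

**Proof.** The operator $q=\Psi^\dagger\sigma_z\Psi$ has spectrum $\{-1,0,1\}$, and $(n_\uparrow-\frac12)(n_\downarrow-\frac12)=\frac{q^2}2-\frac14$. With $r=U/(2\cosh1-2)$ and $b=-\mu-r\sinh1$, it follows that

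$$
h=\Psi^\dagger(b\sigma_z+\eta\sigma_x)\Psi-r(e^{-q}-1)+U/4 .
$$

Take a Dyson expansion in the terms $re^{-q}$. Up to a constant, $e^{-\beta H}$ becomes the expectation of a quadratic evolution in which $e^{-q_i}$ is inserted at the points of $\phi_i$. Here $\phi_1,\dots,\phi_N$ are independent Poisson processes of rate $r$ on $[0,\beta)$.

Fix one site and its configuration $\phi$. The trace of its evolution is $w(\phi)=\det(1+B)=2+\operatorname{tr}B$, where $B\in SL_2(\mathbb R)$ is the one-particle evolution over $[0,\beta]$. The matrix $\sigma_zB\sigma_z$ is a product of matrices with nonnegative entries, so $w(\phi)>0$. The two-point function, in our convention, is $g_\phi=A_\phi^{-1}$, where

$$
A_\phi=\sigma_x\partial_\tau+bJ+\eta .
$$

This operator acts on antiperiodic, piecewise $H^1$ functions with $\psi(\tau+)=e^{-\sigma_z}\psi(\tau-)$ for $\tau\in\phi$. The product $\psi_1\psi_2$ is continuous and periodic, so

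$$
\langle\psi,A_\phi\psi\rangle=\int(\psi_1\psi_2)'+\eta|\psi|^2=\eta|\psi|^2 .
$$

Hence $g_\phi\in\mathcal M$, and $g_\phi$ is injective.

To prove compactness, let $g^0_\phi$ be the corresponding inverse with $b=\eta=0$. The two components of $\psi$ then decouple. The kernel for the first component is

$$
\frac{e^{-\#(\phi\cap(\tau',\tau])}}{1+e^{-\#\phi}},\qquad\tau'<\tau<\tau'+\beta,
$$

and the kernel for the second is minus its transpose. These kernels are bounded by one and have uniformly bounded variation in each variable. They therefore form a precompact set in $L^2$. Moreover

$$
g_\phi=g_\phi^0-g_\phi^0(bJ+\eta)g_\phi=g^0_\phi-g_\phi(bJ+\eta)g_\phi^0 ,\qquad\|g_\phi\|\le1/\eta .
$$

Let $\Pi_L$ project onto the frequencies $|\omega|\le L$. The last display shows that $\|g_\phi\|_2$ is bounded, and that $(1-\Pi_L)g_\phi$ and $g_\phi(1-\Pi_L)$ tend to zero in $\|\cdot\|_2$ uniformly in $\phi$. So $\{g_\phi\}$ is precompact.

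Let $P_0$ be the law of $g_\phi$ under the Poisson measure reweighted by $w$. Fix all the $\phi_i$, and add a one-body term $\Psi^\dagger Y(\tau)\Psi$ whose diagonal site blocks vanish. Expand in $Y$ and apply Wick's theorem. All self-contractions vanish, so the resulting series is that of $\det_2$ [Si05, Ch. 9], and the trace equals

$$
\prod_iw(\phi_i)\cdot{\det}_2(1+\mathbf g\,\sigma_xY). \tag{4}
$$

Taking $Y=T\otimes\sigma_z$ and averaging gives the first formula in (3). The constant is fixed by the case $T=0$. The same expansion at one site gives the second formula. ∎

We shall also need the *probe propagators*

$$
k_{\lambda,\mathsf h}=\lambda(\partial_\tau+\mathsf h)^{-1}\sigma_x,\qquad\lambda\in[0,1],\quad \mathsf h=\mathsf h^\top\in\mathbb R^{2\times2},\quad\|\mathsf h-3\eta\sigma_x\|\le\eta .
$$

They are stationary and lie in $\mathcal M$. Let $\mathcal K$ be the compact set formed by these operators and the support of $P_0$. Lemma 4 provides a compact convex set $\mathcal C$ that contains all cavity fields arising below.

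For a probability measure $P$ on $\mathcal K$ and an accretive Hilbert–Schmidt operator $X$, define

$$
dP^X\propto e^{\ell(g,X)}\,dP(g).
$$

By (3), $G_{\rm imp}(X)=\int g[X]\,dP_0^X$. Using (2), a DMFT solution is therefore the same as a stationary Hilbert–Schmidt family $\mathbf M\in\mathcal M^N$, with all $M_i(\omega)$ invertible, such that

$$
X_i=\Delta_i(\mathbf M),\qquad M_i[X_i]=\int g[X_i]\,dP_0^{X_i}. \tag{5}
$$

Its functional is

$$
\Omega=\sum_i\log Z_{\rm imp}(X_i)+f(\mathbf M)-\sum_i\ell(M_i,X_i). \tag{6}
$$

### 3.2 The NMF approximation

For a product measure $Q=\prod_i Q_i$ on $\mathcal K^N$, put

$$
\mathcal Z_P=\int e^f\,dP^{\otimes N},\qquad \mathcal E_P(Q)=\mathbb E_Qf-\sum_i\mathrm D_{\rm KL}(Q_i\|P).
$$

Jensen's inequality gives $\mathcal E_P(Q)\le\log\mathcal Z_P$.

On $\mathcal K\times\mathcal C$ the function $\ell$ is bounded and Lipschitz in $X$, because $d_X\ell=\operatorname{Tr}(g[X]\,dX)$. By (2), changing one coordinate changes $f$ by at most $C$. Consequently, for $X_i,X_i'\in\mathcal C$,

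$$
\Big|\mathcal E_P\Big(\prod_iP^{X_i}\Big)-\mathcal E_{P'}\Big(\prod_iP'^{\,X'_i}\Big)\Big|\le C\sum_i\big(\|X_i-X_i'\|_2+\|P-P'\|_{\rm TV}\big). \tag{7}
$$

**Proposition 2.** *For every $P$ on $\mathcal K$, we have $\log\mathcal Z_P=\sup_Q\mathcal E_P(Q)+o(N)$.*

**Proof.** Fix $\epsilon\in(0,1)$. We first predict the cavity fields from few coordinates. By Lemma 3(ii), $\Delta_i(\mathbf g)$ is within $\epsilon$ of a sum $\sum_wF_w$ over closed walks at $i$ of length at most $k_0(\epsilon)$. The term $F_w$ depends only on the coordinates in the set $V(w)$ of vertices of $w$ other than $i$. The same lemma gives

$$
\sum_w\|F_w\|_2\le C_\epsilon,\qquad \sum_{w:\,j\in V(w)}\|F_w\|_2\le C_\epsilon/D\quad(j\ne i).
$$

Let $S$ contain each site independently with probability $\epsilon$, and put

$$
\hat X_i=\sum_w\epsilon^{-|V(w)|}\,\mathbf 1\{V(w)\subseteq S\}\,F_w .
$$

This is a function of $S$ and $\mathbf g_S$, with mean $\sum_wF_w$ over $S$. Two of its terms are independent unless their sets $V(w)$ meet. Its variance is therefore at most $C_\epsilon/D$. Projecting $\hat X_i$ onto the convex set $\mathcal C$ can only bring it closer to $\Delta_i(\mathbf g)$, so we may assume $\hat X_i\in\mathcal C$.

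Let $d\nu\propto e^f\,dP^{\otimes N}$. For large $D$, averaging over $S$ produces a fixed set $S$ with

$$
|S|+\sum_i\mathbb E_\nu\|\Delta_i(\mathbf g)-\hat X_i(\mathbf g_S)\|_2\le3\epsilon N .
$$

Let $\nu'$ be the conditional law of $\mathbf g_{S^c}$ given $\mathbf g_S$, and let $Q'=\prod_{i\notin S}P^{\hat X_i}$. By (2), the law of $g_i$ given all other coordinates is $P^{\Delta_i(\mathbf g)}$. Tensorization of entropy [BLM13, Ch. 4] gives

$$
\mathbb E\,\mathrm D_{\rm KL}(\nu'\|Q')\le\sum_{i\notin S}\mathbb E_\nu\mathrm D_{\rm KL}\big(P^{\Delta_i(\mathbf g)}\,\|\,P^{\hat X_i}\big)\le C\epsilon N .
$$

Put $F=f-\log(dQ'/dP^{\otimes S^c})$. The chain rule and the nonnegativity of relative entropy give

$$
\log\mathcal Z_P=\mathbb E_\nu f-\mathrm D_{\rm KL}(\nu\|P^{\otimes N})\le\mathbb E\,\mathbb E_{\nu'}F .
$$

For fixed $\mathbf g_S$, the function $F$ has differences bounded by $C$. Marton's transportation inequality [BLM13, Ch. 8] yields

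$$
\mathbb E_{\nu'}F\le\mathbb E_{Q'}F+C\sqrt{N\,\mathrm D_{\rm KL}(\nu'\|Q')} .
$$

Finally, $\mathbb E_{Q'}F\le\mathcal E_P(P^{\otimes S}\otimes Q')+C|S|$. Hence $\log\mathcal Z_P\le\sup_Q\mathcal E_P(Q)+C\sqrt\epsilon N$ for large $D$. Since $\epsilon$ is arbitrary, this completes the proof. ∎

### 3.3 From the NMF functional to the DMFT equations

**Proposition 3.** *For every product measure $Q$ on $\mathcal K^N$ there is a unique pair $(\mathbf X,\mathbf M)$, with Hilbert–Schmidt $M_i\in\mathcal M$, such that*

$$
X_i=\Delta_i(\mathbf M),\qquad M_i[X_i]=\int g[X_i]\,dQ_i. \tag{8}
$$

*It satisfies $\sum_i\mathbb E_Q\|\Delta_i(\mathbf g)-X_i\|_2^2=o(N)$. Moreover $\mathcal E_P(Q)=\mathcal F_P(Q)+o(N)$, where*

$$
\mathcal F_P(Q)=f(\mathbf M)+\sum_i\Big(\int\ell(g,X_i)\,dQ_i-\ell(M_i,X_i)-\mathrm D_{\rm KL}(Q_i\|P)\Big).
$$

We call $(\mathbf X,\mathbf M)$ the *medium* of $Q$.

**Proof.** Take the sets $\mathcal U,\mathcal V$ of Lemma 5. Given $\mathbf X\in\mathcal U$, Lemma 1(ii) shows that the second equation of (8) has a unique solution $\mathbf M$ in the complex version of $\mathcal M^N$. The map $\mathbf X\mapsto(\Delta_i(\mathbf M))_i$ is holomorphic from $\mathcal U$ into $\mathcal V$, and it preserves real operators. By Lemma 5 it has a unique fixed point, which is real. By Lemma 4, $\|M_i\|_2\le C$ and $X_i\in\mathcal C$.

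For $u\in[0,1]$, let $\mathbf m$ have independent coordinates with laws $(1-u)\delta_{M_j}+uQ_j$. The $u$-derivative of an expectation is a sum over $j$. Its $j$-th term is the mean effect of replacing $m_j=M_j$ by a sample from $Q_j$. Put

$$
e_i=\|\Delta_i(\mathbf m)-X_i\|_2\le C,\qquad e(u)=\sum_i\mathbb Ee_i^2,
$$

so that $e(0)=0$.

For $j\neq i$, let $\Gamma^{(ij)}$ be $\Gamma$ with $m_i=m_j=0$, and let $\gamma_{ij}=\|\Gamma^{(ij)}_{ij}\|\,\|\Gamma^{(ij)}_{ji}\|$. By Lemma 2,

$$
\Delta_i(\mathbf m)=\Delta_i(\mathbf m^{(j)})-\Gamma^{(ij)}_{ij}\,m_j[Y]\,\Gamma^{(ij)}_{ji},\qquad Y=\Delta_j(\mathbf m^{(i)}). \tag{9}
$$

So any change of $m_j$ moves $\Delta_i$ by at most $C\gamma_{ij}$ in $\|\cdot\|_2$. By symmetry, $\|Y-X_j\|_2\le e_j+C\gamma_{ij}$.

The mean change is smaller. By (8), the operator $\int(g[Y]-M_j[Y])\,dQ_j$ vanishes at $Y=X_j$, and it is Lipschitz in $Y$. The mean change of $\Delta_i$ therefore has norm at most $C\gamma_{ij}(e_j+\gamma_{ij})$. Expanding the square,

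$$
e'(u)\le C\sum_{i\ne j}\mathbb E\big[\gamma_{ij}(e_i+\gamma_{ij})(e_j+\gamma_{ij})+\gamma_{ij}^2\big]\le C\,e(u)+o(N).
$$

The last step uses $\sum_j\gamma_{ij}\le C$ and $\max\gamma_{ij}=o(1)$, from Lemma 3(iii). Grönwall's inequality gives $e(u)=o(N)$ uniformly in $u$. The case $u=1$ is the first assertion. By (2),

$$
\frac d{du}\mathbb Ef(\mathbf m)=\sum_j\mathbb E\Big[\int\ell(g,\Delta_j(\mathbf m))\,dQ_j-\ell(M_j,\Delta_j(\mathbf m))\Big].
$$

Replacing each $\Delta_j(\mathbf m)$ by $X_j$ costs $o(N)$ in total. Integrating over $u$ gives the second assertion. ∎

**Proposition 4.** *$\mathcal F_P$ attains its maximum, and every maximizer satisfies $Q_i=P^{X_i}$, where $(\mathbf X,\mathbf M)$ is its medium. If $P$ is shift invariant, the same holds for the maximum over $Q$ with shift-invariant factors. In that case the medium is stationary.*

**Proof.** In this proof, constants may depend on $N$ and $T$. By Lemma 1(iii), the map in Proposition 3 is Lipschitz in $Q$ for the Wasserstein distance $W_1$ on $(\mathcal K,\|\cdot\|_2)$. By Lemma 5, its fixed point $\mathbf X$ is Lipschitz in $Q$ in operator norm. Applying Lemma 1(iii) once more shows that $\mathbf M$, and then $\mathbf X$, is Lipschitz in $\|\cdot\|_2$. Hence $\mathcal F_P$ is weakly upper semicontinuous, and it attains its maximum by compactness.

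Let $Q$ be a maximizer, and put $Q_i^u=(1-u)Q_i+uP^{X_i}$. The medium of $Q^u$ is within $O(u)$ of that of $Q$. Regard

$$
f(\mathbf M)+\sum_i\Big(\int\ell(g,X_i)\,dQ_i-\ell(M_i,X_i)\Big)
$$

as a smooth function of independent variables $(\mathbf X,\mathbf M)$. By (2), equations (8) make both its partial derivatives vanish. The change of medium thus contributes only $O(u^2)$. Relative entropy is convex, and

$$
\int\ell(g,X_i)\,dQ_i-\mathrm D_{\rm KL}(Q_i\|P)=\log\int e^{\ell(g,X_i)}\,dP-\mathrm D_{\rm KL}(Q_i\|P^{X_i}). \tag{10}
$$

It follows that

$$
0\ge\mathcal F_P(Q^u)-\mathcal F_P(Q)\ge u\sum_i\mathrm D_{\rm KL}(Q_i\|P^{X_i})-O(u^2).
$$

So $Q_i=P^{X_i}$. If $Q$ has shift-invariant factors, its medium is stationary by uniqueness. When $P$ is also shift invariant, so are the factors of $Q^u$, and the same argument applies. ∎

### 3.4 Translation invariance in imaginary time

Let $\bar X$ denote the average of an operator $X$ over time shifts.

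**Proposition 5.** *We have $\log\mathcal Z_{P_0}\le\sup\mathcal E_{P_0}(Q)+o(N)$, where the supremum is over $Q$ with shift-invariant factors.*

**Proof.** A *probe* is a triple $a=(\lambda,\mathsf h,\Phi)$. Here $\lambda>0$ and $\mathsf h$ are as in Section 3.1, and $\Phi(\tau)$ is a smooth, $\beta$-periodic, real symmetric $2\times2$ matrix. Put

$$
k_a^\delta=\lambda\,e^{-\delta\Phi}(\partial_\tau+\mathsf h)^{-1}e^{\delta\Phi}\sigma_x,\qquad \mathcal J_a(X)=\partial_\delta\,\ell(k_a^\delta,X)\big|_{\delta=0}.
$$

The symmetric part of the inverse of $k_a^\delta/\lambda$ is at least $2\eta-O(\delta)$. So $k_a^\delta\in\mathcal M$ for small $|\delta|$.

Fix $\epsilon\in(0,\frac12)$. By Lemma 6, the continuous functions $\mathcal J_a$ have no common zero on the compact set $\{X\in\mathcal C:\|X-\bar X\|_2\ge\epsilon\}$. Hence there are finitely many probes, labelled $1,\dots,A$, such that

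$$
\|X-\bar X\|_2\le\epsilon+C_\epsilon\sum_{a=1}^A|\mathcal J_a(X)|\qquad(X\in\mathcal C). \tag{11}
$$

Let $P=(1-\epsilon)P_0+\frac\epsilon A\sum_a\delta_{k_a^0}$. We record the mixture label of each site, using label $0$ for $P_0$. Let $Q$ maximize $\mathcal F_P$, with medium $(\mathbf X,\mathbf M)$. By Propositions 2–4,

$$
Q_i=P^{X_i},\qquad\mathcal E_P(Q)=\log\mathcal Z_P+o(N).
$$

In particular, every probe label has $Q_i$-probability at least $1/C_\epsilon$.

Let $s_{ia}$ be the sign of $\mathcal J_a(X_i)$, and let $\delta>0$ be small. Define $\mathbf g^\delta$ by replacing $g_i$ with $k_a^{s_{ia}\delta}$ whenever site $i$ has label $a\ge1$. We bound $\mathcal Z^\delta=\int e^{f(\mathbf g^\delta)}dP^{\otimes N}$ from both sides.

*Upper bound.* Fix all the labels. Let $H'$ be the self-adjoint Hamiltonian with on-site term $h_i$ at sites of label $0$, and $\Psi_i^\dagger\mathsf h\Psi_i$ at probe sites. Its hopping matrix is

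$$
\mathsf T=\big(\sqrt{\lambda_i\lambda_j}\,T_{ij}\sigma_z\big)_{ij},
$$

where $\lambda_i=1$ at sites of label $0$. Let $\boldsymbol\Phi(\tau)$ be block diagonal, with block $s_{ia}\Phi(\tau)$ at a site carrying probe $a$, and zero at the other sites.

By (4) and cyclicity of $\det_2$, the contribution of these labels to $\mathcal Z^\delta$ is a positive constant, independent of $\delta$, times

$$
\operatorname{Tr}\,\mathcal T\exp\Big(-\int_0^\beta\big(H'+\Psi^\dagger Y(\tau)\Psi\big)\,d\tau\Big),\qquad Y=e^{\delta\boldsymbol\Phi}\,\mathsf T\,e^{-\delta\boldsymbol\Phi}-\mathsf T .
$$

The first-order term of $Y$ is skew-symmetric. Also $\mathsf T$ has trace norm at most $2\sqrt N\|T\|_2\le2N$. Hence the symmetric part of $Y$ has trace norm at most $C_\epsilon\delta^2N$. The same bound holds for the operator norm of the Hermitian part of $\Psi^\dagger Y\Psi$.

Apply Trotter's formula, Hölder's inequality for Schatten norms, and the bound $\|e^{O}\|\le e^{\|\operatorname{Re}O\|}$. The trace is then at most $e^{C_\epsilon\delta^2N}\operatorname{Tr}e^{-\beta H'}$ in absolute value. Summing over the labels,

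$$
\log\mathcal Z^\delta\le\log\mathcal Z_P+C_\epsilon\delta^2N .
$$

*Lower bound.* By Lemma 2, the second derivative of $f$ in a direction $\dot{\mathbf m}$ is

$$
-\sum_{i,j}\operatorname{Tr}(\Gamma_{ij}\dot m_j\Gamma_{ji}\dot m_i).
$$

By Lemma 3(iii), this is at most $C_\epsilon N\max_i\|\dot m_i\|_2^2$ in absolute value on the segment from $\mathbf g$ to $\mathbf g^\delta$. Taylor's formula and (2) give

$$
f(\mathbf g^\delta)-f(\mathbf g)\ge\delta\sum_i\sum_{a\ge1}\mathbf 1\{i\text{ has label }a\}\,s_{ia}\,\mathcal J_a(\Delta_i(\mathbf g))-C_\epsilon\delta^2N .
$$

Take expectations under $Q$, and replace $\Delta_i(\mathbf g)$ by $X_i$ using Proposition 3. Jensen's inequality then yields

$$
\log\mathcal Z^\delta\ge\log\mathcal Z_P+\frac{\delta}{C_\epsilon}\sum_{i,a}|\mathcal J_a(X_i)|-C_\epsilon\delta^2N-o(N).
$$

Compare the two bounds, and let $D\to\infty$ and then $\delta\to0$. We obtain $\sum_{i,a}|\mathcal J_a(X_i)|=o(N)$. By (11),

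$$
\sum_i\|X_i-\bar X_i\|_2\le\epsilon N+o(N).
$$

Since $\mathcal Z_P\ge(1-\epsilon)^N\mathcal Z_{P_0}$, inequality (7) gives

$$
\log\mathcal Z_{P_0}\le\mathcal E_P(Q)+2\epsilon N+o(N)\le\mathcal E_{P_0}\Big(\prod_iP_0^{\bar X_i}\Big)+C\epsilon N+o(N).
$$

The last constant $C$ does not depend on $\epsilon$, and each $P_0^{\bar X_i}$ is shift invariant. ∎

### 3.5 Proof of Theorem 1 and Corollary 1

**Proof of Theorem 1.** Take any DMFT solution, and put $Q=\prod_i P_0^{X_i}$. By (5), $(\mathbf X,\mathbf M)$ is the medium of $Q$. By (3), (6) and (10),

$$
\Omega=N\log z+\mathcal F_{P_0}(Q). \tag{12}
$$

Proposition 3 and Jensen's inequality give $\Omega\le\log Z+o(N)$.

Conversely, let $Q$ maximize $\mathcal F_{P_0}$ among product measures with shift-invariant factors. By Proposition 4, its medium is stationary and solves (5). Write $R_i=M_i[X_i]$. Since $P_0$ is carried by injective operators, for $v\ne0$ we have

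$$
\langle v,R_iv\rangle\ge\eta\int|g[X_i]v|^2\,dQ_i>0 .
$$

So $R_i$ is injective, hence so is $M_i$, and every $M_i(\omega)$ is invertible. We have therefore found a DMFT solution. By (12) and Propositions 3 and 5, it satisfies $\Omega\ge\log Z-o(N)$. ∎

**Proof of Corollary 1.** The field term has norm at most $\eta N$, so $|\log Z-\log Z_0|\le\beta\eta N$. Also $0\le\log Z_0+\beta E_0\le N\log4$. Now apply Theorem 1. ∎

### 3.6 Proof of Theorem 2

**Proof.** Let $\|m_j\|_2\le C$ for all $j$. The ball of radius $D$ around $i$ is a tree. Once $m_i=0$, distinct neighbours of $i$ are decoupled within this ball.

Apply Lemma 3(i) to $\mathbf m^{(i)}$ with $R=D$, first for $V=K_i$ and then for $V=E_j$, $j\sim i$. This gives

$$
\Delta_i(\mathbf m)=\frac1D\sum_{j\sim i}J^\top G(\mathbf m^{(i)})_{jj}J+o(1).
$$

By (2), (9) and Lemma 3(iii), we may restore site $i$. Thus, in $\|\cdot\|_2$,

$$
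\Delta_i(\mathbf m)=\frac1D\sum_{j\sim i}J^\top G(\mathbf m)_{jj}J+o(1). \tag{13}
$$

We next simplify the functional. For $s\in[0,1]$, put $X_i(s)=\Delta_i(s\mathbf m)$ and $G_i(s)=G(s\mathbf m)_{ii}$. Their derivatives are bounded in $\|\cdot\|_2$, by Lemmas 1–3. By (2),

$$
\frac d{ds}\Big(f(s\mathbf m)-\sum_i\ell(sm_i,X_i)\Big)=-\sum_i\operatorname{Tr}(G_i\dot X_i).
$$

Integrate by parts, and use (13) together with the symmetry of the bilinear form $\operatorname{Tr}(GJ^\top G'J)$. At $s=1$ we obtain

$$
f(\mathbf m)-\sum_i\ell(m_i,X_i)=-\frac12\sum_i\operatorname{Tr}(G_iX_i)+o(N). \tag{14}
$$

In the present convention, (1) reads $X_A=J^\top G_{\rm imp}(X_B)J$, and the same with $A$ and $B$ exchanged. The expression in the theorem reads

$$
\tfrac12\big[\log Z_{\rm imp}(X_A)+\log Z_{\rm imp}(X_B)-\operatorname{Tr}(G_{\rm imp}(X_A)X_A)\big]. \tag{15}
$$

In the non-bipartite case, take both $A$ and $B$ below to be the whole vertex set.

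For the upper bound, take DMFT solutions with $\Omega=\log Z+o(N)$. By (13) and the eigenvalue assumption, the $X_i$ are within $o(1)$, in mean square, of their averages over the two sides. These averages lie in the compact set $\mathcal C$. Along a subsequence they converge to a stationary pair, which solves (1) by (13) and continuity of $G_{\rm imp}$. By (6) and (14), $\Omega/N$ converges to (15) along this subsequence.

For the lower bound, fix a solution of (1). Put $Y_i=X_A$ or $X_B$ according to the side of $i$, and let $Q_i=P_0^{Y_i}$. Then $\mathbf Y$ is a fixed point of the holomorphic map

$$
\mathcal U\to\mathcal V,\qquad \mathbf Y'\mapsto\Big(\frac1D\sum_{j\sim i}J^\top\Big(\int g[Y'_j]\,dQ_j\Big)J\Big)_i .
$$

By (8) and (13), this map moves the medium $\mathbf X$ of $Q$ by $o(1)$. Lemma 5 gives $\max_i\|X_i-Y_i\|=o(1)$. By Lemma 1(iii) and (13), the same holds in $\|\cdot\|_2$. By (10) and (14), $\log z+\mathcal F_{P_0}(Q)/N$ converges to (15). Proposition 3 and Jensen's inequality finish the proof. ∎

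## 4. Auxiliary Results

**Lemma 1.** *Let $m,m'\in\mathcal M$ be compact, and let $X,X'$ be accretive.*

*(i) The operator $1+mX$ is invertible, with inverse $1-m[X]X$. The operator $R=m[X]$ satisfies*

$$
\langle v,Rv\rangle\ge\eta|Rv|^2+\langle Rv,XRv\rangle\quad\text{for all }v, \tag{16}
$$

*and so belongs to $\mathcal M$.*

*(ii) The compact operators $R$ satisfying (16) form a convex set. Each of them equals $M[X]$ for a unique $M\in\mathcal M$, namely $M=(1-RX)^{-1}R$.*

*(iii) We have*

$$
m[X]-m[X']=m[X](X'-X)m[X'],\qquad m[X]-m'[X]=(1+mX)^{-1}(m-m')(1+Xm')^{-1}.
$$

*These identities also hold for the inverse map $R\mapsto R[-X]$.*

*On the complexified space, with real parts in the inequalities, all this remains true when $\operatorname{Re}X\ge-\eta/2$. The only change is that $R$ need not belong to $\mathcal M$, but it is accretive with norm at most $2/\eta$.*

**Proof.** If $u=-mXu$, then $\eta|u|^2\le-\langle Xu,u\rangle$, so $u=0$. The Fredholm alternative gives invertibility. If $u=Rv$, then $u=m(v-Xu)$, which gives (16).

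The right side of (16) is convex in $R$. If $u=RXu$, then (16) with $v=Xu$ gives $u=0$, so $1-RX$ is invertible. If $u=Mv$, then $u=R(v+Xu)$, and (16) gives $\langle v,u\rangle\ge\eta|u|^2$. Part (iii) is the resolvent identity. The complex case has the same proof. ∎

**Lemma 2.** *The identities (2) hold. With $\Gamma^{(j)}=\Gamma(\mathbf m^{(j)})$,*

$$
\Gamma=\Gamma^{(j)}-\Gamma^{(j)}E_j\,m_j[\Delta_j]\,E_j^\top\Gamma^{(j)},\qquad df=\sum_i\operatorname{Tr}(\Gamma_{ii}\,dm_i),\qquad d\Gamma=-\Gamma\,(d\mathbf m)\,\Gamma .
$$

**Proof.** We have $\Gamma=\mathbb T(1+\mathbf m\mathbb T)^{-1}$. The resolvent identity gives the formula for $d\Gamma$, as well as

$$
\Gamma-\Gamma^{(j)}=-\Gamma^{(j)}E_jm_jE_j^\top\Gamma .
$$

Solving for $E_j^\top\Gamma$ proves the first formula and shows that $\Gamma_{jj}=(1+\Delta_jm_j)^{-1}\Delta_j$. Since $G=\mathbf m-\mathbf m\Gamma\mathbf m$, we get $G_{jj}=m_j[\Delta_j]$.

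If $\mathbf m$ has finite rank, then $\operatorname{Tr}(\mathbf m\mathbb T)=0$, so $\det_2$ equals $\det$. The first identity of (2) is then Sylvester's identity. The general case follows by approximating $m_j$ with $\Pi_Lm_j\Pi_L\in\mathcal M$. Differentiating that identity gives $df$. ∎

**Lemma 3.** *Let $m_j\in\mathcal M$ and $\|m_j\|_2\le B$ for all $j$. Constants may depend on $B$. Fix a site $i$. For $R\geq1$, let $\chi$ project onto the ball of radius $R$ around $i$, and put $G_R=\mathbf m[\chi\mathbb T\chi]$.*

*(i) If $V:\mathfrak h\to\mathfrak h^N$ has range supported within distance one of $i$, then*

$$
\|GV\|_2+\|\mathbb TGV\|_2\le C\|\mathbf mV\|_2,\qquad\|(G-G_R)V\|_2\le CR^{-1/2}\|\mathbf mV\|_2 .
$$

*(ii) For each $\epsilon>0$ and each site $j$, the operator $K_j^\top GK_i$ is within $\epsilon$, in $\|\cdot\|_2$, of a sum $\sum_wF_w$ over walks from $i$ to $j$ of length at most $k_0(\epsilon)$. Each $F_w$ is a fixed continuous function of the $m_l$ on $w$, and*

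$$
\sum_w\|F_w\|_2\le C_\epsilon D^{-\operatorname{dist}(i,j)/2}.
$$

*For $j=i$, the walks through a given $l\ne i$ contribute at most $C_\epsilon/D$ to this last sum.*

*(iii) We have*

$$
\sum_j\big(\|\Gamma_{ij}\|^2+\|\Gamma_{ji}\|^2\big)\le C,\qquad\sum_{j\ne i}\gamma_{ij}\le C,\qquad\max_{j\ne i}\gamma_{ij}=o(1).
$$

**Proof.** (i) Let $W$ be multiplication by $(1+\operatorname{dist}(i,\cdot))^{1/2}$. The matrix $T$ connects only spheres around $i$ of equal or consecutive radii. By Assumption 1 and the Schur test, its blocks between radius $r$ and radius $r$ or $r+1$ have norm at most $\sqrt{\kappa(r+1)}$. Hence

$$
|\mathbb Tu|\le C|Wu|,\qquad\big|[W^p,\mathbb T]u\big|\le C|W^{p-1}u|\quad(p=1,2).
$$

If $u=Gy$, then $u=\mathbf m(y-\mathbb Tu)$. Since $W$ commutes with $\mathbf m$,

$$
W^pu=G\big(W^py-[W^p,\mathbb T]u\big).
$$

Use $\|G\|\le1/\eta$, with $p=1$ and then $p=2$, to get $|W^2Gy|\le C|W^2y|$. Now $GV=\mathbf mV-G\mathbb T\mathbf mV$, and $\mathbb T\mathbf mV$ is supported within distance two of $i$. So $u=GVv$ satisfies $|W^2u|\le C|\mathbf mVv|$. This gives the first bound.

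Restricting the equation for $u$ to the ball gives $\chi u=G_R(Vv-\chi\mathbb T(1-\chi)u)$. Therefore

$$
|u-G_RVv|\le C|W(1-\chi)u|\le CR^{-1/2}|W^2u| ,
$$

which gives the second bound.

(ii) We have $\|\mathbf mK_i\|_2\le B$. By (i), we may replace $G$ by $G_R$ with $R=R(\epsilon)$. Put

$$
S=\frac{\chi\mathbb T\chi}{2\eta},\qquad O=2\eta\mathbf m-1,\qquad Y=S(1+S)^{-1}.
$$

The operator $S$ is skew-symmetric with $\|S\|\le C\sqrt R$. So $\|Y\|\le\theta$ for some $\theta=\theta(R)<1$, while $\|O\|\le1$. From $1+\mathbf m\chi\mathbb T\chi=(1+OY)(1+S)$ we get

$$
G_R=(1+S)^{-1}\sum_{k\ge0}(-OY)^k\,\mathbf m .
$$

Truncate the series, and approximate $(1+S)^{-1}$ by a polynomial in $S$. We obtain $\mathsf q(\mathbf m,\chi\mathbb T\chi)\,\mathbf m$, where the noncommutative polynomial $\mathsf q$ does not depend on the graph or on $\mathbf m$. Expanding it gives a sum over walks, in which a walk of length $k$ contributes at most $C_\epsilon D^{-k/2}$.

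It remains to count walks of length $k$ from $j$ to $i$, where $\operatorname{dist}(i,j)=r$. At most $(k-r)/2$ steps increase the distance to $i$, and each has at most $D$ choices. Every other step has at most $\kappa k$ choices. So there are at most $C_kD^{(k-r)/2}$ such walks. For closed walks through $l\neq i$, apply this count to the parts before and after a visit to $l$.

(iii) We have $\Gamma E_i=K_i-\mathbb TGK_i$, so (i) gives the column bound. The row bound follows by transposition, which replaces $(\mathbf m,T)$ by $(\mathbf m^\top,-T)$.

For $j\ne i$, we have $\Gamma_{ji}=T_{ji}J+K_j^\top GK_i$. By (ii), its norm is at most $\epsilon+C_\epsilon D^{-1/2}$ for every $\epsilon$. Applying this with $m_i=m_j=0$ gives $\gamma_{ij}=o(1)$.

Finally, with $Y'=\Delta_j(\mathbf m^{(i)})$, Lemma 2 gives

$$
\Gamma^{(ij)}_{ij}=\Gamma^{(i)}_{ij}(1+m_jY'),\qquad\Gamma^{(ij)}_{ji}=(1+Y'm_j)\Gamma^{(i)}_{ji}.
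$$

Cauchy–Schwarz and the row and column bounds for $\Gamma^{(i)}$ give $\sum_j\gamma_{ij}\le C$. ∎

**Lemma 4.** *Let $\mathcal K^+\supseteq\mathcal K$ consist of all $M\in\mathcal M$ such that $M[X]=\int g[X]\,dQ$ for some probability measure $Q$ on $\mathcal K$ and some accretive $X$ with $\|X\|\le1/\eta$. Then $\mathcal K^+$ is bounded in $\|\cdot\|_2$. There is a compact, convex, shift-invariant set $\mathcal C$ of accretive Hilbert–Schmidt operators, independent of $T$, that contains $\Delta_i(\mathbf m)$ for all $\mathbf m\in(\mathcal K^+)^N$.*

**Proof.** For $L\geq 0$, put

$$
t_L(X)=\|X(1-\Pi_L)\|_2+\|(1-\Pi_L)X\|_2,\qquad t_L^*=\sup_{g\in\mathcal K}t_L(g).
$$

Then $t_0(X)=2\|X\|_2$, and $t_L^*\to0$ as $L\to\infty$. With $R=M[X]$, we have

$$
g[X]=(1-g[X]X)g=g(1-Xg[X]),\qquad M=(1+MX)R=R(1+XM).
$$

These identities give $t_L(M)\le Ct_L^*$ on $\mathcal K^+$.

Since $\Pi_L$ commutes with $J$, Lemma 3(i) with $V=K_i(1-\Pi_L)$ gives

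$$
\|\Delta_i(\mathbf m)(1-\Pi_L)\|_2\le C\max_j\|m_j(1-\Pi_L)\|_2 .
$$

The transposed bound holds too. So we may take $\mathcal C$ to be the set of accretive $X$ with $t_L(X)\le Ct_L^*$ for all $L$. ∎

**Lemma 5.** *In the space of $N$-tuples of bounded operators on the complexification of $\mathfrak h$, with the maximum norm, let*

$$
\mathcal U=\{\|X_i\|<3/\eta,\ \inf\operatorname{spec}\operatorname{Re}X_i>-\eta/2\ \text{for all } i\},\qquad\mathcal V=\{\|X_i\|\le2/\eta,\ \operatorname{Re}X_i\ge0\ \text{for all } i\}.
$$

*A holomorphic map $F:\mathcal U\to\mathcal V$ has a unique fixed point $\mathbf X$, which is the limit of its iterates. For $\mathbf Y\in\mathcal V$ we have $\|\mathbf Y-\mathbf X\|\le C\|F(\mathbf Y)-\mathbf Y\|$, where $C$ depends only on $\eta$.*

**Proof.** We use the Earle–Hamilton theorem [EH70, Ha03]. It concerns a holomorphic map of a bounded domain in a Banach space into a subset at distance $\varrho>0$ from the complement. Such a map is a strict contraction for the Carathéodory–Reiffen metric, with a ratio that depends only on $\varrho$ and the diameter of the domain. This metric is at least the norm distance divided by the diameter. On the convex set $\mathcal V$, it is at most the norm distance divided by $\varrho$. The lemma follows from the contraction principle. ∎

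**Lemma 6.** *If $X\in\mathcal C$ and $\mathcal J_a(X)=0$ for every probe $a$, then $X$ is stationary.*

**Proof.** Let $X(\omega,\omega')$ denote the $2\times2$ Fourier blocks of $\sigma_xX$. Divide $\mathcal J_a(X)$ by $\lambda$ and let $\lambda\to0$. We obtain

$$
\sum_\omega\operatorname{tr}\big((i\omega+\mathsf h)^{-1}c_\omega\big)=0 ,
$$

where $c_\omega$ are the diagonal Fourier blocks of the commutator $[\Phi,\sigma_xX]$. They are square summable. By linearity we may take $\Phi=\Phi_0e^{-i\xi\tau}$, with $\Phi_0$ real symmetric and $0\ne\xi\in\frac{2\pi}\beta\mathbb Z$. Then

$$
c_\omega=\Phi_0X(\omega+\xi,\omega)-X(\omega,\omega-\xi)\Phi_0 .
$$

The series is real analytic in the real symmetric matrix $\mathsf h$, and it vanishes on an open set. It therefore vanishes identically. Differentiate it at $\mathsf h=tI$ in a symmetric direction $V$. This gives

$$
\sum_\omega(i\omega+t)^{-2}\operatorname{tr}(Vc_\omega)=0\qquad\text{for all real }t.
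$$

The left side is meromorphic in $t$, so each $\operatorname{tr}(Vc_\omega)$ vanishes. Equivalently,

$$
\operatorname{tr}\Big(V\Phi_0\big(X(\omega+\xi,\omega)-X(\omega,\omega-\xi)^\top\big)\Big)=0 .
$$

The products $V\Phi_0$ span all $2\times2$ matrices. Thus $\|X(\omega+\xi,\omega)\|_2$ is constant along each progression of step $\xi$. By square summability it is zero. All off-diagonal Fourier blocks therefore vanish, and $X$ is stationary. ∎
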